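\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\rej}{\mathrm{rej}}
\newcommand{\sink}{\mathrm{sink}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

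\title{Undecidability of secure two-party computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two semi-honest parties hold private inputs $x$ and $y$ and wish to draw a
common output from a given law $f(\cdot\mid x,y)$ without learning anything
else. The deterministic functions for which this is possible with
information-theoretic security were characterised in 1989, and the
corresponding question for randomised functions on general finite input sets
has remained open. We show that no effective characterisation exists. The
existence of a perfectly secure protocol is undecidable, and so is the
existence of statistically secure protocols, even when one party holds a
single bit. The basic step resembles the inversion of contamination models:
removing one product law from another leaves a product law when the two share
a marginal, and this operation is one message of a protocol. A cycle of five
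inversions simulates a step of a probabilistic automaton, and an explicit
bi-convex function shows that no other protocol can bypass the automaton. As
an application, it is undecidable whether a separable quantum instrument can
be implemented by local operations and classical communication, either in
finitely many rounds or in the limit, even when one party holds a single qubit.
\end{abstract}

\section{Introduction}\label{sec:intro}

In secure function evaluation, Alice holds an input $x\in X$, Bob holds an
input $y\in Y$, and they exchange messages in order to obtain a common random
output $z\in Z$ with law
\begin{equation}\label{eq:model}
  f(z\mid x,y),\qquad f\ge0,\qquad\sum_{z\in Z}f(z\mid x,y)=1 .
\end{equation}
The three sets are finite and the entries of $f$ are rational. The parties
follow the protocol, have private randomness and unlimited computing power,
and share no trusted setup. The protocol is secure if each of them learns no
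more than what follows from its own input and the output.

The first question about this model is which functions $f$ have a secure
protocol. For deterministic functions the answer is a combinatorial
decomposability condition \citep{CK,Beaver,Kushilevitz}, and the same condition
applies if a vanishing statistical error is allowed \citep{MPR09,KMR}. For
randomised functions the question is a long-standing open problem; see the
survey of \citet{MPR13}. A necessary condition follows from \citet{Kilian}, and
\citet{DP} settled the case of three outputs. \citet{BKMN22} recast the problem
geometrically and showed how to decide whether a protocol with a prescribed
number of rounds exists. The number of rounds needed cannot be bounded in terms
of the sizes of $X$, $Y$ and $Z$ \citep{BKMN23}. \citet{BKMN25} nevertheless
obtained a decision procedure with no bound on the rounds. It rests on
lamination hulls in which each party moves along a line, which is the setting
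of one-bit inputs. To our knowledge, decidability for general input sets has
remained open, for perfect as well as for statistical security.

Our approach has a parallel in statistics. To test independence in a contamination
model $L=(1-p)F_0+pF$ with $F_0$ known, \citet{LMV} solve for $F$ and observe
that its distance from product form is governed by an exact quadratic in
$1/p$. The leading coefficient is, up to sign, the product of the two marginal
gaps between $L$ and $F_0$. Our functions involve a degenerate case of this identity. We
prescribe a path of product laws along which that coefficient vanishes, and
invert each law of the path with respect to the next. The recovered components
are again products, and we take them as the outputs of $f$. This leads to three
results.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item From an instance of Post's correspondence problem we compute a function
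  $f$ with $Y=\{0,1\}$. It has a perfectly secure protocol if and only if the
  instance has a finite solution, and statistically secure protocols if and
  only if the instance has an infinite solution (Theorem~\ref{thm:main}).
\item Both notions of secure computability are therefore undecidable, and the
  communication needed for perfect security admits no computable bound
  (Corollary~\ref{cor:undec}).
\item The same functions show that implementability by local operations and
  classical communication (LOCC) is undecidable, in its finite and its
  asymptotic form (Corollary~\ref{cor:locc}). So is membership in the
  bi-convex hull of a finite set (Corollary~\ref{cor:hull}).
\end{enumerate}

Several other ingredients have a history. The description of protocols by
alternating convex splittings, and their analysis by bi-convex functions, go
back to \citet{AH}; in the present context the geometric description is that
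of \citet{BKMN22}. Our cycle is a relative of the four-point spiral of
\citet{AH} and \citet{Tartar}, and interpolation from a grid was used for
separately convex functions by \citet{MP}. The encoding of Post's problem by
stochastic matrices is classical \citep[see][]{BC}. What is new here is a way
to make a protocol execute an arbitrary word in two matrices, and nothing
else, together with a way to fix the output probabilities without knowing the
word.

Section~\ref{sec:families} builds the inverted families and bounds what
protocols can do with them. Section~\ref{sec:undec} gives the reduction and the
main theorem, Section~\ref{sec:appl} the two applications, and
Section~\ref{sec:disc} the remaining questions. The proofs are gathered in the
Appendix.

\paragraph{Notation.} For a vector or matrix $a$, $\n a$ is the sum of the
absolute values of its entries and $m(a)$ is the sum of its entries. Distances
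refer to $\n\cdot$, inequalities are entrywise, $e_q$ is a basis vector and
$\one$ is the all-ones vector. The matrix $a\otimes b$ has entries $a(x)b(y)$.
A function is \emph{sublinear} if it is convex and positively homogeneous. The
cone generated by a set consists of its finite nonnegative combinations; no
closure is taken. The letter $\sigma$ ranges over $\{-1,1\}$, $w$ denotes a
finite word in these two letters, $|w|$ its length and $\varnothing$ the empty
word.

\section{Inverted families and their protocols}\label{sec:families}

\subsection{Protocols, trees and the contrast}

A \emph{protocol} is a finite rooted tree. At each internal node one party
selects a child, with probabilities that depend on its input. The leaf $\tau$
that is reached is the transcript, and it carries an output $z(\tau)\in Z$.

\begin{definition}[Security]\label{def:secure}
A protocol is \emph{$\varepsilon$-secure} for $f$ if there are Markov kernels
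$S_A$ and $S_B$, the simulators, such that for every $(x,y)$ the law of
$(\tau,z(\tau))$ is within total variation distance $\varepsilon$ of each of
the laws
\[
  (\tau,z)\mapsto f(z\mid x,y)\,S_A(\tau\mid x,z),\qquad
  (\tau,z)\mapsto f(z\mid x,y)\,S_B(\tau\mid y,z).
\]
The function $f$ is \emph{perfectly computable} if it has a $0$-secure
protocol, and \emph{statistically computable} if it has an
$\varepsilon$-secure protocol for every $\varepsilon>0$.
\end{definition}

This is the usual semi-honest definition. A party's private coins can be
simulated from its input and the transcript, and announcing the common output
at the end does not affect security.

The probability of reaching a node on inputs $(x,y)$ factors as
$\alpha(x)\beta(y)$, where $\alpha$ and $\beta$ are the products of the
transition probabilities of Alice and of Bob. Every protocol thus defines a
\emph{splitting tree}: a finite tree whose nodes carry pairs
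$(\alpha,\beta)\in\R_+^X\times\R_+^Y$, with root $(\one,\one)$, such that the
children of $(\alpha,\beta)$ are
\begin{equation}\label{eq:split}
  \text{either }(\alpha_i,\beta)\text{ with }\sum_i\alpha_i=\alpha,
  \qquad\text{or }(\alpha,\beta_i)\text{ with }\sum_i\beta_i=\beta .
\end{equation}
We often specify a node by the matrix $\alpha\otimes\beta$, since positive
scalars can be moved from one factor to the other.

Write $M_z$ for the matrix $(x,y)\mapsto f(z\mid x,y)$. We say that $f$ has
\emph{product form} if $M_z=A_z\otimes B_z$ with $A_z,B_z\ge0$ for every $z$.
For such a function, the \emph{contrast} of a splitting tree $\T$ is
\begin{equation}\label{eq:contrast}
  d_f(\T)=\sum_{\tau\text{ leaf of }\T}\ \min_{z\in Z,\ s\ge0}
  \n{\alpha_\tau\otimes\beta_\tau-sM_z}.
\end{equation}
The tree \emph{realises} $f$ if its leaves can be labelled by outputs so that
$\alpha_\tau\otimes\beta_\tau=s_\tau M_{z(\tau)}$, where $s_\tau\ge0$ and
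$\sum_{z(\tau)=z}s_\tau=1$ whenever $M_z\ne0$.

\begin{lemma}[Security and the contrast]\label{lem:contrast}
Let $f$ have product form and let $\rho$ be its smallest positive entry.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item A splitting tree that realises $f$ is the tree of a $0$-secure protocol.
\item The tree of an $\varepsilon$-secure protocol satisfies
  $d_f(\T)\le6|X||Y|\varepsilon/\rho$.
\end{enumerate}
\end{lemma}

\subsection{A cycle of five inversions}

Suppose that both the mixture $L=a\otimes b$ and the known component
$F_0=a'\otimes b'$ of a contamination model are products. With $t=1/p$, the
inverted component $F=tL+(1-t)F_0$ satisfies
\begin{equation}\label{eq:inversion}
  F-\bigl(ta+(1-t)a'\bigr)\otimes\bigl(tb+(1-t)b'\bigr)
  =t(1-t)\,(a-a')\otimes(b-b'),
\end{equation}
as one checks by expanding. This is a special case of Lemma~2.1 of \citet{LMV}.
If $a=a'$ or $b=b'$, then $F$ is a product with the same shared factor, and
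$L=(1-p)F_0+pF$ is a splitting as in~\eqref{eq:split}. We use it with $p=1/2$.
The inverted components have negative entries at first; a change of
coordinates will remove them.

An \emph{automaton} consists of a finite state set $\Q$, two rational
column-stochastic matrices $H_{-1},H_1$ acting on $V=\R^{\Q}$, and a rational
probability vector $v_\varnothing$. For $w=\sigma_1\cdots\sigma_n$ put
\[
  H_w=H_{\sigma_1}\cdots H_{\sigma_n},\qquad v_w=H_wv_\varnothing ,
\]
and let $D$ be the cone generated by all the vectors $v_w$.

Take $X=\{-2,\dots,2\}\times\Q$ and $Y=\{0,1\}$. A vector $a\in E=\R^X$ has
five blocks $a_{-2},\dots,a_2\in V$, and $\iota_j:V\to E$ is the inclusion of
block $j$. On Bob's side we use five equally spaced vectors,
\[
  b_j=(1-j/2,\ 1+j/2),\qquad j=-2,\dots,2,
\]
so that $b_0=\one$. For a letter $\sigma$ and $u\in V$, Table~\ref{tab:cycle}
defines six products $L_{\sigma,r}(u)$. Consecutive ones share a factor, so the
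inversions
\begin{equation}\label{eq:F}
  F_{\sigma,r}(u)=2L_{\sigma,r-1}(u)-L_{\sigma,r}(u),\qquad r=1,\dots,5,
\end{equation}
are products too.

\begin{table}[h]
\centering
\caption{The cycle attached to the letter $\sigma$.}\label{tab:cycle}
\smallskip
\begin{tabular}{clll}
\toprule
$r$ & $L_{\sigma,r}(u)$ & $F_{\sigma,r}(u)$ & speaker\\
\midrule
0 & $\iota_0H_\sigma u\otimes b_0$ & & \\
1 & $\iota_\sigma u\otimes b_0$
  & $(2\iota_0H_\sigma u-\iota_\sigma u)\otimes b_0$ & Alice\\
2 & $\iota_\sigma u\otimes b_\sigma$
  & $\iota_\sigma u\otimes b_{-\sigma}$ & Bob\\
3 & $\iota_{2\sigma}u\otimes b_\sigma$
  & $(2\iota_\sigma u-\iota_{2\sigma}u)\otimes b_\sigma$ & Alice\\
4 & $\iota_{2\sigma}u\otimes b_0$
  & $\iota_{2\sigma}u\otimes b_{2\sigma}$ & Bob\\
5 & $\iota_0u\otimes b_0$
  & $(2\iota_{2\sigma}u-\iota_0u)\otimes b_0$ & Alice\\
\bottomrule
\end{tabular}
\end{table}

With $\kappa=1/32$, the relations~\eqref{eq:F} telescope to
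\begin{equation}\label{eq:telescope}
  \iota_0H_\sigma u\otimes b_0
  =\sum_{r=1}^52^{-r}F_{\sigma,r}(u)+\kappa\,\iota_0u\otimes b_0 .
\end{equation}
One cycle therefore undoes one step of the automaton.

\subsection{Explicit form of the inverted families}

The output set is $Z=(\{-1,1\}\times\{1,\dots,5\}\times\Q)\cup\{\bot\}$, and we
put
\[
  N_{(\sigma,r,q)}=2^{-r}F_{\sigma,r}(e_q),\qquad
  N_\bot=\iota_0v_\varnothing\otimes b_0 .
\]
A \emph{weight vector} is a triple $c=(c_{-1},c_1,c_\bot)\in V\times V\times\R$.
It gives the output $z=(\sigma,r,q)$ the weight $c_z=c_\sigma(q)$.
By~\eqref{eq:telescope},
\begin{equation}\label{eq:sum}
  \sum_{z\in Z}c_zN_z=\iota_0\Lambda c\otimes b_0,\qquad
  \Lambda c:=\sum_\sigma(H_\sigma-\kappa I)c_\sigma+c_\bot v_\varnothing .
\end{equation}
Call $c$ \emph{admissible} if $c\ge0$, $\Lambda c\ge0$ and $\Lambda c\ne0$. In
that case
\begin{equation}\label{eq:U}
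  (U_ca)(x)=\frac{a(x)+m(a)}{(\iota_0\Lambda c)(x)+m(\Lambda c)}
\end{equation}
defines an invertible linear map of $E$ with $U_c\iota_0\Lambda c=\one$. Up to a
positive scalar, the first factor of each $N_z$ has total mass $1$ and entries
at least $-1$, so its image under $U_c$ is nonnegative. Hence
\begin{equation}\label{eq:fc}
  f_c(z\mid x,y)=c_z\,(U_cN_z)(x,y),
\end{equation}
where $U_c$ acts on the first factor, is a function of the
type~\eqref{eq:model} and has product form. It is rational if $c$ is, and it is
a locally Lipschitz function of the admissible vector $c$.

Each word has its own weight vector. Let $[u]_\sigma$ be the weight vector with
$c_\sigma=u$ and all other entries zero, and define
\begin{equation}\label{eq:cw}
  P_\sigma c=\kappa c+[\Lambda c]_\sigma,\qquad
  c(\varnothing)=(0,0,1),\qquad c(\sigma w)=P_\sigma c(w).
\end{equation}
Since $\Lambda P_\sigma=H_\sigma\Lambda$, induction gives $\Lambda c(w)=v_w$,
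$c(w)\ge0$ and $\n{c(w)}\le2$. Let $\W$ be the cone generated by the $c(w)$.

\begin{proposition}\label{prop:protocol}
Let $c\ne0$ be a nonnegative combination of vectors $c(w)$ with $|w|\le n$. Then
$c$ is admissible, and $f_c$ is realised by a splitting tree of depth at most
$5n+2$.
\end{proposition}

\subsection{What an arbitrary protocol can achieve}

A protocol for $f_c$ need not follow the cycles of Table~\ref{tab:cycle}. The
next result, which is the core of the paper, shows that it is constrained by
the automaton all the same.

\begin{proposition}\label{prop:ident}
Let $c$ be admissible.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If some splitting tree has $d_{f_c}(\T)=0$, then $\Lambda c\in D$.
\item Suppose that a linear form $\lambda$ on $V$ and an integer $n_1\ge1$
  satisfy
  \begin{equation}\label{eq:lambda}
    \lambda(v_w)\le0\ \text{ for all }w,\qquad
    \lambda(H_we_q)\le0\ \text{ for all }q\in\Q\text{ and }|w|=n_1 .
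  \end{equation}
  If $\lambda(\Lambda c)>0$, then $\inf_\T d_{f_c}(\T)>0$, the infimum being
  taken over splitting trees of all sizes.
\end{enumerate}
\end{proposition}

\begin{remark}
The two letters are placed on opposite sides of $b_0$ for a reason. Alice may
divide her state between blocks $-1$ and $1$. Bob's next message can then go
either way, so each of the two parts must be acceptable on its own. This is
what prevents her from applying different letters to arbitrary fragments of
one state.
\end{remark}

\section{Reduction and undecidability}\label{sec:undec}

\subsection{The automaton}

An instance $\I$ of Post's correspondence problem is a list
$(g_1,h_1),\dots,(g_k,h_k)$ of pairs of nonempty words over a two-letter
alphabet. For a sequence of indices $J=j_1j_2\cdots$ write
$g_J=g_{j_1}g_{j_2}\cdots$, and likewise $h_J$. A \emph{solution} is a nonempty
sequence $J$, finite or infinite, with $g_J=h_J$. We use two known facts.
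\begin{itemize}[leftmargin=*]
\item The existence of a finite solution is undecidable \citep{Post}. It is
  $\Sigma^0_1$-complete, by the usual reduction from the halting problem
  \citep[Section~5.2]{Sipser}.
\item The existence of an infinite solution is undecidable \citep{Ruohonen},
  and $\Pi^0_1$-complete \citep{Finkel}.
\end{itemize}
Larger alphabets are reduced to two letters by a code of fixed length.

\begin{lemma}[Encoding]\label{lem:automaton}
From $\I$ one can compute an automaton with $16k+19$ states, three of which are
named $\acc$, $\rej$ and $\sink$, with the following properties. Here
$v^\ast=(e_\acc+e_\rej)/2$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $H_1^{k+1}v=m(v)e_\sink$ for all $v\in V$, and some $v_w$ charges both
  $\acc$ and $\rej$.
\item If $\I$ has a finite solution, then $v_w=v^\ast$ for some $w$. Otherwise
  $v^\ast+se_\sink\notin D$ for every real $s$.
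\item If $\I$ has an infinite solution, there are words $w_n$ with
  $|w_n|\le(k+1)n+1$ and $\n{v_{w_n}-v^\ast}\le25^{-n}$. Otherwise there are
  $\lambda$ and $n_1$ satisfying~\eqref{eq:lambda}, with $\lambda(v^\ast)>0$
  and $\lambda(e_\sink)=0$.
\end{enumerate}
\end{lemma}

\subsection{Choice of the weights}

A function must specify the probability of every output. The weights $c(w)$
used by a solution depend on that solution, which the reduction does not know.
We therefore add a large mass on the state $\sink$. This mass can follow any
mixture of words, and so it can use up whatever weights the solution leaves
over.

\begin{lemma}[Absorbing the unknown weights]\label{lem:weights}
For the automaton of Lemma~\ref{lem:automaton} one can compute a rational
affine map $v\mapsto\widehat c(v)$, from $V$ to weight vectors, such that:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\widehat c(v^\ast)$ is admissible, and
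  $\Lambda\widehat c(v^\ast)=v^\ast+se_\sink$ for some $s\ge0$;
\item for every word $w$, the vector $\widehat c(v_w)-c(w)$ is a nonnegative
  combination of vectors $c(w')$, where $w'$ ranges over a finite set that does
  not depend on $w$.
\end{enumerate}
\end{lemma}

\subsection{Main result}

Define $f_\I=f_{\widehat c(v^\ast)}$. This is a rational function of product
form with $Y=\{0,1\}$, and it is computable from $\I$.

\begin{theorem}\label{thm:main}
Let $\I$ be an instance of Post's correspondence problem and $f=f_\I$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The following are equivalent: $\I$ has a finite solution; some splitting
  tree realises $f$; $f$ is perfectly computable; some splitting tree has
  $d_f(\T)=0$.
\item The following are equivalent: $\I$ has an infinite solution; $f$ is a
  limit of functions of product form that are realised by splitting trees; $f$
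  is statistically computable; $\inf_\T d_f(\T)=0$. When they hold, $f$ has
  $O(25^{-n})$-secure protocols with $O(n)$ messages.
\end{enumerate}
\end{theorem}

\begin{corollary}[Undecidability]\label{cor:undec}
Consider rational functions~\eqref{eq:model} with $|Y|=2$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Perfect computability is $\Sigma^0_1$-complete, and statistical
  computability is $\Pi^0_1$-hard. In particular both are undecidable.
\item There is no computable map $\beta$ such that every perfectly computable
  $f$ has a $0$-secure protocol exchanging at most $\beta(f)$ bits.
\end{enumerate}
\end{corollary}

\begin{remark}
For $f_\I$, either the error can be made exponentially small in the number of
messages, or it stays above a positive constant for all protocols. The
statistical part of Corollary~\ref{cor:undec} is thus unchanged if one asks for
negligible error and polynomially many rounds.
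\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Local operations and classical communication}

A bipartite quantum instrument is \emph{finite-round LOCC} if it can be carried
out by a finite tree of local instruments whose outcomes are announced, followed
by a grouping of the leaves into outputs. It is \emph{asymptotically LOCC} if it
is a limit of such instruments. Every LOCC instrument is separable, that is, it
has Kraus operators of product form. The converse fails \citep{Bennett}, and
the LOCC classes are notoriously hard to describe; see \citet{CLMOW} for their
structure and \citet{Cohen} for a search procedure for finite protocols. To a
function of product form we attach the separable instrument on
$\C^X\otimes\C^Y$ with one Kraus operator per output,
\begin{equation}\label{eq:kraus}
  K_z=\diag\bigl(\sqrt{A_z}\bigr)\otimes\diag\bigl(\sqrt{B_z}\bigr).
\end{equation}

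\begin{corollary}\label{cor:locc}
The instrument attached to $f_\I$ is finite-round LOCC if and only if $\I$ has a
finite solution, and asymptotically LOCC if and only if $\I$ has an infinite
solution. Both properties are therefore undecidable for separable instruments
on $\C^n\otimes\C^2$ whose Kraus operators are diagonal, with square roots of
rationals as entries.
\end{corollary}

\subsection{Bi-convex hulls}

A subset of $\R^n\times\R^{n'}$ is \emph{bi-convex} if all its sections in
either factor are convex. The bi-convex hull of a set is the smallest bi-convex
set that contains it \citep{AH}.

\begin{corollary}\label{cor:hull}
It is undecidable whether a rational point belongs to the bi-convex hull of a
finite set of rational points of $\R^n\times\R$, where $n$ is part of the input.
\end{corollary}

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:main} rules out any decidable extension of the
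Beaver--Kushilevitz criterion to all randomised functions. The obstruction does
not lie in the conditions on individual outputs, since every $f_\I$ has product
form. It lies in the order in which information has to be released.

The alphabets of $f_\I$ have sizes $|X|=80k+95$, $|Y|=2$ and $|Z|=160k+191$.
They depend on the number of pairs of $\I$ and not on the lengths of the words.
We have not tried to make them small, and we do not know the least size of $X$
at which undecidability begins. The case $|X|=3$, $|Y|=2$ is the first one to
examine. Security against parties who deviate from the protocol is a separate
question, which is not treated here.

\appendix
\section{Proofs}\label{app:proofs}

\subsection{Key quantities and two auxiliary lemmas}

Both parts of Proposition~\ref{prop:ident} are proved with the linear maps
$\pi_j:E\to V$ and the closed convex cones $\Gamma_j\subset E$ of
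Table~\ref{tab:key}.

\begin{table}[h]
\centering
\caption{Maps and cones attached to the vectors $b_j$.}\label{tab:key}
\smallskip
\begin{tabular}{cll}
\toprule
$j$ & $\pi_j(a)$ & $\Gamma_j$\\
\midrule
$0$ & $a_0+2H_{-1}a_{-1}+2H_1a_1+\frac12(a_{-2}+a_2)$ & $E$\\
$\sigma$ & $a_\sigma+2a_{2\sigma}$
  & $\{a:\ a_0=a_{-2\sigma}=0,\ a_{-1}\ge0,\ a_1\ge0\}$\\
$2\sigma$ & $0$ & $\iota_{2\sigma}V$\\
\bottomrule
\end{tabular}
\end{table}

\begin{lemma}[The outputs]\label{lem:outputs}
Each $N_z$ has the form $a\otimes b_j$ with $a\in\Gamma_j$. Moreover
$\pi_j(a)=0$ if $z\ne\bot$, while $j=0$ and $\pi_0(a)=v_\varnothing$ if
$z=\bot$.
\end{lemma}

\begin{proof}
The case $z=\bot$ is immediate. For the others, read Table~\ref{tab:cycle} with
$u=e_q\ge0$. In row~1, $\pi_0(2\iota_0H_\sigma u-\iota_\sigma u)
=2H_\sigma u-2H_\sigma u=0$. In row~2, $\iota_\sigma u$ lies in
$\Gamma_{-\sigma}$ and has zero blocks $-\sigma$ and $-2\sigma$. In row~3,
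$2\iota_\sigma u-\iota_{2\sigma}u$ lies in $\Gamma_\sigma$ and its image under
$\pi_\sigma$ is $2u-2u=0$. In row~4, $\iota_{2\sigma}u\in\Gamma_{2\sigma}$. In
row~5, $\pi_0(2\iota_{2\sigma}u-\iota_0u)=u-u=0$.
\end{proof}

Every $\beta\in\R_+^2$ can be written in exactly one way as
$\beta=\sum_j\mu_j(\beta)b_j$, with coefficients $\mu_j(\beta)\ge0$ that vanish
outside two consecutive indices. The functions $\mu_j$ are positively
homogeneous, continuous and piecewise linear.

\begin{lemma}[Interpolation]\label{lem:interp}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $\mathcal J\subset\{-2,\dots,2\}$ is an interval, possibly empty, then
  $\{\beta:\mu_j(\beta)=0\text{ for all }j\notin\mathcal J\}$ is a convex cone.
\item If $2\theta_j\le\theta_{j-1}+\theta_{j+1}$ for $j=-1,0,1$, then
  $\beta\mapsto\sum_j\mu_j(\beta)\theta_j$ is sublinear on $\R_+^2$.
\end{enumerate}
\end{lemma}

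\begin{proof}
The set in~(i) is the cone generated by the $b_j$ with $j\in\mathcal J$. On the
segment $\{m(\beta)=2\}$, the function in~(ii) is the linear interpolation of a
convex sequence at equally spaced points. It is convex there, so its
homogeneous extension is sublinear.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:contrast}}

(i) At a node where $\alpha$ is split, Alice selects child $i$ with probability
$\alpha_i(x)/\alpha(x)$, and arbitrarily if $\alpha(x)=0$. Bob does likewise.
The leaf $\tau$ is then reached with probability
$\alpha_\tau(x)\beta_\tau(y)=s_\tau f(z(\tau)\mid x,y)$. Given $z$, both
simulators return a leaf $\tau$ labelled $z$ with probability $s_\tau$. This
reproduces the law of $(\tau,z(\tau))$ exactly.

(ii) The two simulated laws are within $\ell^1$-distance $4\varepsilon$ of each
other. Hence
\begin{equation}\label{eq:sim}
  \sum_\tau|S_A(\tau\mid x,z)-S_B(\tau\mid y,z)|\le4\varepsilon/\rho
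  \qquad\text{whenever }M_z(x,y)>0 .
\end{equation}
For each $z$ choose $y_z$ that maximises $B_z$, and put
$s_\tau=S_B(\tau\mid y_{z(\tau)},z(\tau))$. If $M_z(x,y)>0$, then
$M_z(x,y_z)>0$ by the product form, so~\eqref{eq:sim} applies at $(x,y_z)$.
Comparing first with Alice's simulator, we get for every $(x,y)$
\[
  \sum_\tau\bigl|\alpha_\tau(x)\beta_\tau(y)-s_\tau M_{z(\tau)}(x,y)\bigr|
  \le2\varepsilon+\sum_zM_z(x,y)\,\frac{4\varepsilon}\rho
  \le\frac{6\varepsilon}\rho .
\]
Summing over $(x,y)$ gives the bound. \qed

\subsection{Proof of Proposition~\ref{prop:protocol}}

Let $E_+=\{a\in E:\ a(x)+m(a)\ge0\text{ for all }x\}$. We first build, for each
word $w$, a tree $\T_w$ that obeys the rule~\eqref{eq:split} and has these
properties:
\begin{itemize}[leftmargin=*]
\item its nodes lie in $E_+\times\R_+^2$, its root is $\iota_0v_w\otimes b_0$,
  and its depth is at most $5|w|+1$;
\item each leaf has a label $z$ and is a nonnegative multiple of $N_z$, and the
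  multiples carried by the leaves labelled $z$ add up to $c(w)_z$.
\end{itemize}
The tree $\T_\varnothing$ is the single leaf $N_\bot$. To build $\T_{\sigma w}$,
put $u=v_w$, start from $L_{\sigma,0}(u)=\iota_0v_{\sigma w}\otimes b_0$, and
split successively
\[
  2^{-(r-1)}L_{\sigma,r-1}(u)=2^{-r}F_{\sigma,r}(u)+2^{-r}L_{\sigma,r}(u),
  \qquad r=1,\dots,5 .
\]
By Table~\ref{tab:cycle}, the three terms share their second factor for odd $r$
and their first factor for even $r$. Next split each node
$2^{-r}F_{\sigma,r}(u)$ into the leaves $u(q)N_{(\sigma,r,q)}$, $q\in\Q$, which
share their second factor. At the remaining node,
$\kappa\,\iota_0v_w\otimes b_0$, attach $\T_w$ multiplied by $\kappa$. All first
factors lie in $E_+$ because $u\ge0$. The multiples add up to
$[u]_\sigma+\kappa c(w)=c(\sigma w)$, as required.

Now let $c=\sum_w\gamma_wc(w)$ with $\gamma_w\ge0$ not all zero. Then $c\ge0$,
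and $\Lambda c=\sum_w\gamma_wv_w$ is nonnegative and nonzero, so $c$ is
admissible. Split $\iota_0\Lambda c\otimes b_0$ into the roots of the trees
$\gamma_w\T_w$, and apply $U_c$ to all first factors. Since $U_c$ maps $E_+$
into $\R_+^X$ and $\iota_0\Lambda c$ to $\one$, the result is a splitting tree.
By~\eqref{eq:fc} it realises $f_c$. \qed

\subsection{Proof of Proposition~\ref{prop:ident}}

Given a splitting tree, replace each node $(\alpha,\beta)$ by $(a,\beta)$ with
$a=U_c^{-1}\alpha$. The rule~\eqref{eq:split} is preserved, and the root
becomes $(\iota_0\Lambda c,b_0)$.

\medskip
(i) Let $C_j=\{a\in\Gamma_j:\ \pi_j(a)\in D\}$. These are convex cones that
contain $0$.

\emph{Step 1: if $i<j<l$, then $C_i\cap C_l\subset C_j$.} There are three cases.
\begin{itemize}[leftmargin=*]
\item Let $a\in C_0\cap C_{2\sigma}$. Then $a=\iota_{2\sigma}u$ with
  $u/2=\pi_0(a)\in D$. So $a\in\Gamma_\sigma$ and $\pi_\sigma(a)=2u\in D$, that
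  is, $a\in C_\sigma$.
\item Let $a\in C_{-1}\cap C_1$. Then $a_0=a_{-2}=a_2=0$, and
  $a_\sigma=\pi_\sigma(a)\in D$ for both letters. The cone $D$ is stable under
  $H_{-1}$ and $H_1$, so $\pi_0(a)=2H_{-1}a_{-1}+2H_1a_1\in D$, that is,
  $a\in C_0$.
\item The remaining pairs are $\{2\sigma,-\sigma\}$ and $\{-2,2\}$. For these
  $\Gamma_i\cap\Gamma_l=\{0\}$.
\end{itemize}

\emph{Step 2: an invariant set.} Define
\[
  \mathcal K=\bigl\{(a,\beta)\in E\times\R_+^2:\
  a\in C_j\text{ for every }j\text{ with }\mu_j(\beta)>0\bigr\}.
\]
For fixed $\beta$, the section of $\mathcal K$ is an intersection of convex
cones. For fixed $a$, the set $\{j:a\in C_j\}$ is an interval by Step~1, so the
section is a convex cone by Lemma~\ref{lem:interp}(i). A node therefore belongs
to $\mathcal K$ as soon as its children do.

\emph{Step 3: conclusion.} Suppose that the contrast vanishes. At each leaf,
either one factor is zero, or the two factors are positive multiples of those
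of some $N_z$. In both cases the leaf is in $\mathcal K$, in the second by
Lemma~\ref{lem:outputs}. Hence the root is in $\mathcal K$, which means that
$\Lambda c=\pi_0(\iota_0\Lambda c)\in D$.

\medskip
(ii) We construct a function that is sublinear in each factor, vanishes at the
outputs and is positive at the root.

\emph{Step 1: a potential on $V$.} Put
\[
  \psi(v)=\max\Bigl\{0,\ \max_{|w|<n_1}\kappa^{-|w|}\lambda(H_wv)\Bigr\}.
\]
As a maximum of finitely many linear forms, $\psi$ is sublinear and Lipschitz.
By~\eqref{eq:lambda}, $\psi(v_\varnothing)=0$, and the empty word gives
$\psi(\Lambda c)\ge\lambda(\Lambda c)>0$. We also have
\begin{equation}\label{eq:contract}
  \psi(H_\sigma v)\le\kappa\,\psi(v)\qquad\text{for }v\ge0 .
\end{equation}
Indeed $\kappa^{-|w|}\lambda(H_wH_\sigma v)
=\kappa\cdot\kappa^{-|w\sigma|}\lambda(H_{w\sigma}v)$. This is at most
$\kappa\psi(v)$ if $|w\sigma|<n_1$, and at most $0$ if $|w\sigma|=n_1$,
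by~\eqref{eq:lambda} and $v\ge0$.

\emph{Step 2: five potentials on $E$.} For constants $R_1,R_2>0$ to be chosen,
let
\[
  \theta_0(a)=\psi(\pi_0a),\qquad
  \theta_\sigma(a)=\tfrac18\psi(\pi_\sigma a)+R_1\dist(a,\Gamma_\sigma),\qquad
  \theta_{2\sigma}(a)=R_2\dist(a,\Gamma_{2\sigma}).
\]
These functions are nonnegative, sublinear and Lipschitz. We choose the
constants so that
\begin{equation}\label{eq:convex}
  2\theta_j(a)\le\theta_{j-1}(a)+\theta_{j+1}(a)
  \qquad\text{for all }a\in E\text{ and }j=-1,0,1 .
\end{equation}

Take first $j=0$. If $a\in\Gamma_{-1}\cap\Gamma_1$, its only nonzero blocks are
$a_{-1},a_1\ge0$. By sublinearity, \eqref{eq:contract} and $4\kappa=1/8$,
\[
  2\theta_0(a)\le4\sum_\sigma\psi(H_\sigma a_\sigma)
  \le\frac18\sum_\sigma\psi(a_\sigma)=\frac18\sum_\sigma\psi(\pi_\sigma a).
\]
The function $2\theta_0-\frac18\sum_\sigma\psi\circ\pi_\sigma$ is thus
nonpositive on $\Gamma_{-1}\cap\Gamma_1$. Let $R_1$ be a Lipschitz constant for
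it, so that it is everywhere at most $R_1\dist(a,\Gamma_{-1}\cap\Gamma_1)$. With
$u^-$ denoting the negative part of $u$,
\[
  \dist(a,\Gamma_{-1}\cap\Gamma_1)
  =\n{a_0}+\n{a_{-2}}+\n{a_2}+\n{a_{-1}^-}+\n{a_1^-}
  \le\sum_\sigma\dist(a,\Gamma_\sigma).
\]
This proves~\eqref{eq:convex} for $j=0$.

Now take $j=\sigma$. If $a=\iota_{2\sigma}u$, then $a\in\Gamma_\sigma$ and
\[
  2\theta_\sigma(a)-\theta_0(a)=\tfrac14\psi(2u)-\psi(u/2)=0 .
\]
So $2\theta_\sigma-\theta_0$ vanishes on $\Gamma_{2\sigma}$. It suffices to let
$R_2$ be a Lipschitz constant for this function, common to both letters.

\emph{Step 3: interpolation.} Define
\[
  \Phi(a,\beta)=\sum_{j=-2}^2\mu_j(\beta)\,\theta_j(a),
  \qquad(a,\beta)\in E\times\R_+^2 .
\]
It is sublinear in $a$ because $\mu_j\ge0$, and sublinear in $\beta$
by~\eqref{eq:convex} and Lemma~\ref{lem:interp}(ii). Its value at a node is
therefore at most the sum of its values at the children. For every splitting
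tree it follows that
\begin{equation}\label{eq:root}
  0<\psi(\Lambda c)=\Phi(\iota_0\Lambda c,b_0)
  \le\sum_\tau\Phi(U_c^{-1}\alpha_\tau,\beta_\tau).
\end{equation}

\emph{Step 4: comparison with the contrast.} Write
$\widetilde\Phi(\alpha,\beta)=\Phi(U_c^{-1}\alpha,\beta)$. On pairs of
probability vectors, $\widetilde\Phi$ is bounded by a constant $R_3$ and is
$R_3$-Lipschitz in each argument. We claim that, for all $\alpha,\beta\ge0$,
$z\in Z$ and $s\ge0$,
\begin{equation}\label{eq:leaf}
  \widetilde\Phi(\alpha,\beta)\le4R_3\,\eta,\qquad
  \eta:=\n{\alpha\otimes\beta-sM_z}.
\end{equation}
Write $\alpha\otimes\beta=t\,\bar\alpha\otimes\bar\beta$ with $t\ge0$ and
probability vectors $\bar\alpha,\bar\beta$. By homogeneity,
$\widetilde\Phi(\alpha,\beta)=t\,\widetilde\Phi(\bar\alpha,\bar\beta)$. If
$sM_z=0$, then $\eta=t$ and the claim is clear. Otherwise write
$sM_z=t'\bar A\otimes\bar B$ in the same way. Lemma~\ref{lem:outputs} and
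$\psi(v_\varnothing)=0$ give $\widetilde\Phi(\bar A,\bar B)=0$. Taking
marginals and total masses, we find $\n{t\bar\alpha-t'\bar A}\le\eta$ and
$|t-t'|\le\eta$. Hence $t\n{\bar\alpha-\bar A}\le2\eta$, and likewise
$t\n{\bar\beta-\bar B}\le2\eta$. The Lipschitz bound now gives~\eqref{eq:leaf}.

By~\eqref{eq:root} and~\eqref{eq:leaf}, every splitting tree satisfies
$d_{f_c}(\T)\ge\psi(\Lambda c)/(4R_3)$. \qed

\subsection{Proof of Lemma~\ref{lem:automaton}}

\emph{Words as affine maps.} Take the alphabet of $\I$ to be the digits
$\{1,3\}$. For a word $g=d_1\cdots d_n$ let
\[
  \varphi_g(t)=\sum_{i=1}^nd_i5^{-i}+5^{-n}t,\qquad t\in[0,1].
\]
Then $\varphi_g$ maps $[0,1]$ into itself,
$\varphi_{gg'}=\varphi_g\circ\varphi_{g'}$, and $g\mapsto\varphi_g(0)\in[0,1)$
is injective because the digits are nonzero. Let $T_g$ be the $2\times2$
column-stochastic matrix that sends the Bernoulli law of parameter $t$ to that
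of parameter $\varphi_g(t)$. The matrices
\[
  G_j=T_{g_j}\otimes T_{g_j}\otimes T_{h_j}\otimes T_{h_j},\qquad j=1,\dots,k,
\]
where $\otimes$ is the Kronecker product, act on laws on $\{0,1\}^4$. Put
$\ell(\xi)=(\xi_1-\xi_3)(\xi_2-\xi_4)\in\{-1,0,1\}$. For $J=j_1\cdots j_r$, the
four coordinates are independent under the law $G_{j_1}\cdots G_{j_r}e_\xi$, so
the mean of $\ell$ under this law is
\begin{equation}\label{eq:ell}
  \ell_J(\xi)=\bigl(\varphi_{g_J}(\xi_1)-\varphi_{h_J}(\xi_3)\bigr)
  \bigl(\varphi_{g_J}(\xi_2)-\varphi_{h_J}(\xi_4)\bigr).
\end{equation}
In particular $\ell_J(0)$ is a square, lies in $[0,1)$, and vanishes exactly
when $g_J=h_J$.

\emph{The automaton.} Let
$\Q=(\{0,\dots,k\}\times\{0,1\}^4)\cup\{\acc,\rej,\sink\}$, and let
$v_\varnothing$ be the point mass at $(1,0)$. The transitions are as follows.
\begin{itemize}[leftmargin=*]
\item $H_1$ sends $(j,\xi)$ to $(j+1,\xi)$ if $j<k$.
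\item $H_{-1}$ sends $(j,\xi)$, for $j\ge1$, to $(0,\xi')$ with $\xi'$ drawn
  from $G_je_\xi$.
\item $H_{-1}$ sends $(0,\xi)$ to $\acc$ with probability $(1+\ell(\xi))/2$, and
  to $\rej$ otherwise.
\item In all other cases the next state is $\sink$.
\end{itemize}
Clearly $H_1^{k+1}$ sends every state to $\sink$.

The counter $j$ evolves deterministically. So either the law $H_we_q$, with
$|w|\ge1$, gives no mass to $\{\acc,\rej\}$, or $q=(j,\xi)$ and
\begin{equation}\label{eq:test}
  H_we_q=v^\ast+\tfrac12\ell_J(\xi)\,(e_\acc-e_\rej),\qquad
  |w|\le(k+1)|J|+1 .
\end{equation}
Here $J$ lists the matrices $G_j$ that were applied, the latest first. The
length bound holds because each of them takes at most $k+1$ letters and the
last transition takes one. When $q=(1,0)$, the sequences $J$ that occur
in~\eqref{eq:test} are exactly the nonempty ones. Since $\ell_J(0)\in[0,1)$,
this completes the proof of~(i).

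(ii) A finite solution $J$ has $\ell_J(0)=0$, which gives a word with
$v_w=v^\ast$. If there is none, every $v_w$ that charges $\{\acc,\rej\}$ gives
strictly more mass to $\acc$ than to $\rej$. The same then holds for every
element of $D$, which excludes $v^\ast+se_\sink$.

(iii) Let $J$ consist of the first $n$ indices of an infinite solution. The
words $g_J$ and $h_J$ have length at least $n$ and agree in their first $n$
digits. Hence $\ell_J(0)\le25^{-n}$, and~\eqref{eq:test} provides $w_n$.

Suppose now that there is no infinite solution. Call a finite sequence $J$
consistent if one of $g_J,h_J$ is a prefix of the other. Prefixes of consistent
sequences are consistent. An infinite sequence with consistent prefixes is a
solution, because the words of $\I$ are nonempty. By K\"onig's lemma there is
thus an $r$ such that no sequence of length $r$ is consistent. Let $r'$ be $r$
times the largest length of a word of $\I$.

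If $|J|\ge r$, the words $g_J$ and $h_J$ have a common prefix $g$ of length less
than $r'$, followed by the digit $1$ in one of them and by $3$ in the other.
The ranges of $\varphi_{g_J}$ and $\varphi_{h_J}$ then lie in
$\varphi_g([\frac15,\frac25])$ and $\varphi_g([\frac35,\frac45])$, in some
order. The two factors in~\eqref{eq:ell} have the same sign and modulus at least
$5^{-r'}$, so $\ell_J(\xi)\ge25^{-r'}$ for every $\xi$.

There is no finite solution either, since repeating one would give an infinite
solution. So $\ell_J(0)>0$ for the finitely many $J$ with $0<|J|<r$. Let
$\delta>0$ be the least of these numbers and of $25^{-r'}$, and put
\[
  \lambda(v)=\delta\bigl(v(\acc)+v(\rej)\bigr)-\bigl(v(\acc)-v(\rej)\bigr),
  \qquad n_1=(k+1)r+1 .
\]
The form $\lambda$ takes the value $\delta-\ell_J(\xi)$ at the
vector~\eqref{eq:test}, and vanishes at vectors that do not charge
$\{\acc,\rej\}$. If $|w|=n_1$ in~\eqref{eq:test}, then $|J|\ge r$. This
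gives~\eqref{eq:lambda}. Finally $\lambda(v^\ast)=\delta$ and
$\lambda(e_\sink)=0$. \qed

\subsection{Proof of Lemma~\ref{lem:weights}}

\emph{A vector that dominates every $c(w)$.} The spaces spanned by
$\{c(w):|w|\le n\}$ increase with $n$. As the maps $P_\sigma$ are linear, they
are constant from the first $n$ at which two consecutive ones agree. We can
therefore compute words $w^1,\dots,w^d$ such that the vectors $c(w^i)$ form a
basis of the span of $\W$. From a rational left inverse of this basis and the
bound $\n{c(w)}\le2$, we compute an integer $R\ge1$ that bounds all coordinates
of all the $c(w)$ in this basis. Put
\[
  c^\sharp=R\sum_{i=1}^dc(w^i),\qquad
  v^\sharp=\Lambda c^\sharp=R\sum_{i=1}^dv_{w^i}.
\]
Then $c^\sharp-c(w)$ is a nonnegative combination of the $c(w^i)$ for every $w$.

Every $v_w$ is a linear combination of the $v_{w^i}$. By
Lemma~\ref{lem:automaton}(i), $v^\sharp$ thus charges $\acc$ and $\rej$.
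Increasing $R$, we may assume that $v^\sharp\ge v^\ast$.

\emph{The affine map.} Define a linear map from $V$ to weight vectors by
\[
  \Xi v=\sum_{i=1}^{k+1}\kappa^{-i}\,[H_1^{i-1}v]_1 .
\]
It preserves nonnegativity. From $\kappa^{-1}P_1c=c+\kappa^{-1}[\Lambda c]_1$
and $\Lambda P_1=H_1\Lambda$, induction on the exponent gives
\begin{equation}\label{eq:power}
  (\kappa^{-1}P_1)^{k+1}c=c+\Xi\Lambda c .
\end{equation}
Since $\Lambda[u]_1=(H_1-\kappa I)u$, the sum $\Lambda\Xi v$ telescopes, and
Lemma~\ref{lem:automaton}(i) gives
\begin{equation}\label{eq:LambdaXi}
  \Lambda\Xi v=\kappa^{-(k+1)}H_1^{k+1}v-v=\kappa^{-(k+1)}m(v)\,e_\sink-v .
\end{equation}
We set $\widehat c(v)=c^\sharp+\Xi(v^\sharp-v)$.

(i) The vector $\widehat c(v^\ast)$ is nonnegative because $v^\sharp\ge v^\ast$.
By~\eqref{eq:LambdaXi},
\[
  \Lambda\widehat c(v^\ast)
  =v^\ast+\kappa^{-(k+1)}m(v^\sharp-v^\ast)\,e_\sink .
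\]

(ii) Applying~\eqref{eq:power} to $c^\sharp-c(w)$ gives
\[
  \widehat c(v_w)-c(w)=(\kappa^{-1}P_1)^{k+1}\bigl(c^\sharp-c(w)\bigr).
\]
The right-hand side is a nonnegative combination of the vectors
$P_1^{k+1}c(w^i)$. By~\eqref{eq:cw} these are the vectors $c(w')$, where $w'$ is
$w^i$ preceded by $k+1$ copies of the letter $1$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Write $c^\ast=\widehat c(v^\ast)$, so that $\Lambda c^\ast=v^\ast+se_\sink$. In
each part we show that the four statements imply one another cyclically.

(i) A finite solution gives a word with $v_w=v^\ast$, by
Lemma~\ref{lem:automaton}(ii). Then $c^\ast\in\W$ by
Lemma~\ref{lem:weights}(ii), and a splitting tree realises $f$ by
Proposition~\ref{prop:protocol}. Such a tree gives a $0$-secure protocol, and a
$0$-secure protocol gives a tree of zero contrast, by Lemma~\ref{lem:contrast}.
A tree of zero contrast gives $v^\ast+se_\sink\in D$, by
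Proposition~\ref{prop:ident}(i). Then $\I$ has a finite solution, by
Lemma~\ref{lem:automaton}(ii).

(ii) Suppose that $\I$ has an infinite solution. Take the words $w_n$ of
Lemma~\ref{lem:automaton}(iii) and put $c^{(n)}=\widehat c(v_{w_n})$. By
Lemma~\ref{lem:weights}(ii) and Proposition~\ref{prop:protocol}, the function
$f_n=f_{c^{(n)}}$ is realised by a tree of depth $O(n)$. The map $\widehat c$ is
affine and $c\mapsto f_c$ is locally Lipschitz, so $\n{f_n-f}=O(25^{-n})$.

Next, let $f_n\to f$ be any functions of product form realised by splitting
trees. A $0$-secure protocol for $f_n$ is $\n{f_n-f}$-secure for $f$, with the
same simulators. So $f$ is statistically computable, and the sequence above
gives the stated rate.

Statistical computability implies $\inf_\T d_f(\T)=0$, by
Lemma~\ref{lem:contrast}(ii).

Finally, suppose that $\I$ has no infinite solution.
Lemma~\ref{lem:automaton}(iii) provides $\lambda$ satisfying~\eqref{eq:lambda}
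with $\lambda(\Lambda c^\ast)=\lambda(v^\ast)>0$. Then $\inf_\T d_f(\T)>0$, by
Proposition~\ref{prop:ident}(ii). \qed

\subsection{Proofs of Corollaries~\ref{cor:undec}, \ref{cor:locc}
and~\ref{cor:hull}}

\emph{Corollary~\ref{cor:undec}.} The hardness statements follow from
Theorem~\ref{thm:main} and the two facts quoted in Section~\ref{sec:undec}. Fix
the shape of a protocol, its speakers and its output labels. The existence of
transition probabilities and simulators that make it $0$-secure for a rational
$f$ is a first-order sentence about the real field, hence decidable
\citep{Tarski}. Enumerating all shapes shows that perfect computability is in
$\Sigma^0_1$. A computable bound on the number of bits would leave finitely many
shapes to test, and would make the problem decidable. \qed

\medskip
\emph{Corollary~\ref{cor:locc}.} Suppose that a splitting tree realises a
function of product form. In the protocol of Lemma~\ref{lem:contrast}(i),
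replace each message by the local instrument whose Kraus operators are diagonal,
with the square roots of the transition probabilities as entries. The Kraus
operator of the leaf $\tau$ is then $\sqrt{s_\tau}\,K_{z(\tau)}$, so the
instrument~\eqref{eq:kraus} is finite-round LOCC. The operator $K_z$ is diagonal
with entries $\sqrt{f(z\mid x,y)}$ and depends continuously on $f$. Both ``if''
statements thus follow from Theorem~\ref{thm:main}.

Conversely, consider a finite-round LOCC instrument on $\C^X\otimes\C^2$ with
outputs in $Z$. Refine each local instrument so that every outcome has a single
Kraus operator, and group the leaves as before; the overall instrument is
unchanged. Each node now carries a product $O^A\otimes O^B$ of local operators.
Put $\alpha(x)=\n{O^Ae_x}_2^2$ and $\beta(y)=\n{O^Be_y}_2^2$, where $\n\cdot_2$
is the Euclidean norm. Local instruments preserve the trace, so these pairs
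form a splitting tree $\T$.

Let $O_\tau$ be the operator at the leaf $\tau$. Decompose it as
$O_\tau=t_\tau K_{z(\tau)}+O_\tau'$, with $O'_\tau$ orthogonal to $K_{z(\tau)}$
for the Hilbert--Schmidt inner product, and put
$\eta=\sum_\tau\n{O'_\tau}_{\mathrm{HS}}^2$. The Choi matrix of the output $z$
is $\sum_{z(\tau)=z}|O_\tau\rangle\langle O_\tau|$. So $\eta$ is the sum over
$z$ of the trace of this matrix against the projection onto the orthogonal
complement of $K_z$. It is therefore a continuous function of the instrument,
and it vanishes at the target instrument~\eqref{eq:kraus}.

For $e=e_x\otimes e_y$ and $z=z(\tau)$ we have
\[
  \bigl|\alpha_\tau(x)\beta_\tau(y)-|t_\tau|^2M_z(x,y)\bigr|
  =\bigl|\,\n{O_\tau e}_2^2-\n{t_\tau K_ze}_2^2\,\bigr|
  \le\n{O'_\tau e}_2\bigl(\n{O_\tau e}_2+\n{t_\tau K_ze}_2\bigr).
\]
Moreover $\n{t_\tau K_z}_{\mathrm{HS}}\le\n{O_\tau}_{\mathrm{HS}}$ and
$\sum_\tau\n{O_\tau}_{\mathrm{HS}}^2=2|X|$. Summing over $x,y,\tau$ and using the
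Cauchy--Schwarz inequality, we obtain $d_f(\T)\le2\sqrt{2|X|\eta}$. An exact
implementation thus gives a tree of zero contrast, and a convergent sequence of
implementations gives $\inf_\T d_f(\T)=0$. Theorem~\ref{thm:main} completes the
proof. \qed

\medskip
\emph{Corollary~\ref{cor:hull}.} For $f=f_\I$, let $S$ be the set of pairs
$(A_z/m(A_z),B_z/m(B_z))$ with $M_z\ne0$. The second components lie on an affine
line, which we identify with $\R$. The bi-convex hull of $S$ consists of the
points obtained from $S$ by finitely many convex combinations, each of which
keeps one component fixed.

Dropping the zero nodes of a splitting tree and normalising both factors
turns~\eqref{eq:split} into combinations of this kind. Conversely, a finite tree
of such combinations rooted at the pair of uniform laws becomes a splitting tree
when each factor is multiplied by the coefficients that its party has chosen
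along the path, and by $|X|$ or $|Y|$ respectively. Hence the pair of uniform
laws is in the hull of $S$ if and only if some splitting tree has zero contrast.
By Theorem~\ref{thm:main}(i), this happens exactly when $\I$ has a finite
solution. \qed

\end{document}
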